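# Nonlinear Diffusion from Brownian Hard Disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by particle approximations of nonlinear diffusion under a height constraint, we study Brownian disks whose only interaction is that they cannot overlap. We prove their hydrodynamic limit in two dimensions at small, fixed area fraction. The empirical density of $N$ disks follows the nonlinear diffusion equation given by the hard disk equation of state, with an error of order $N^{-1/2}\log N$. For gradient drifts the estimate is uniform in time. The proof assumes no ergodicity of the disk dynamics. It combines a weighted estimate for the backward equation with a procedure that releases a disk trapped by its neighbors at subexponential cost.

## 1. Introduction

Heat flow, porous medium flow and congested transport are all instances of the equation
$$\partial_t\rho=\Delta f^*(p)+\nabla\cdot(\rho v),\qquad p\in\partial f(\rho),\tag{PDE}$$
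where $f$ is a convex internal energy density. Craig, Jacobs and Turanova [4] approximate (PDE) by interacting particles for a very general class of $f$. Their class includes energies that are infinite above a maximal density, which model particles that cannot overlap. In the approximating system, however, the constraint is softened, and each particle interacts weakly with a diverging number of neighbors.

This leaves a basic question: do particles that actually cannot overlap obey an equation of the form (PDE)? The standard model is a system of Brownian hard spheres occupying a fixed fraction of the volume. It is expected to follow (PDE), with $f$ the free energy of the hard sphere gas [1, 19]. Rost proved this in one dimension in 1984 [16]. To our knowledge, it has remained open in every higher dimension, at every positive volume fraction.

We prove it in two dimensions, for densities below an absolute constant.

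### 1.1. Main result

Consider disks of diameter $1/L$ on $\mathbb T=\mathbb R^2/\mathbb Z^2$. We dilate space by $L$, so that the disks have diameter one and lie on $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$. Let
$$\Omega_N=\{(x_1,\dots,x_N)\in\mathbb T_L^N:\ |x_i-x_j|>1\text{ for }i\ne j\},\qquad \Omega=\bigsqcup_{N\geq 0}\Omega_N .$$
Functions on $\Omega$ are always symmetric, and we regard a configuration as a finite set $\omega\subset\mathbb T_L$.

The centers perform normally reflected Brownian motion,
$$dx_i=\sqrt2\,L\,dB_i-L\,v(x_i/L)\,dt+\sum_{j\ne i}(x_i-x_j)\,d\ell_{ij},$$
where $\ell_{ij}$ is a collision local time [17]. Since $\Omega_N$ can be irregular, we define the dynamics, as usual, by the semigroup $P_t$ of the Neumann form
$$\mathfrak a(h,\phi)=\sum_i\int_{\Omega_N}\Big(L^2\nabla_ih\cdot\nabla_i\phi+L\,\phi\; v(x_i/L)\cdot\nabla_ih\Big)dx,\qquad h,\phi\in H^1(\Omega_N).\tag{1.1}$$
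This semigroup is analytic on $L^2$ and positivity preserving [14, Chapters 1 and 4], and $P_t1=1$. The law at time $t$ is $\nu_t(A)=\int P_t1_A\,d\nu_0$.

For $p:\mathbb T\to\mathbb R$, the *local Gibbs measure* is the probability measure
$$\psi_p=\frac1{Z_p}\sum_{N\geq0}\frac1{N!}\,1_{\Omega_N}\prod_{i=1}^N e^{p(x_i/L)}\,dx_i .$$
For constant $p$, the hard disk pressure is $f^*(p)=\lim_{L\to\infty}L^{-2}\log Z_p$. Its convex conjugate $f$ is the free energy, which is infinite above the close packing density. We write $R=(f^*)'$, so that at low density the duality relation in (PDE) reads $\rho=R(p)$.

Throughout, $p_*\in\mathbb R$ is a sufficiently negative absolute constant.

**Assumption V** (Velocity field). $v\in C^\infty(\mathbb T;\mathbb R^2)$.

**Assumption S** (Solution). The function $p$ is smooth on $[0,T]\times\mathbb T$, it satisfies $p\le p_*$, and $\rho=R(p)$ solves (PDE).

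**Assumption I** (Initial data). $\nu_0=\psi_{p_0}$.

**Theorem 1.1.** *Under Assumptions V, S and I, there is a constant $C$ such that the following hold for all $L\geq C$ and $t\in[0,T]$.*

*(i) For every measurable $A\subset\Omega$,*
$$\psi_{p_t}(A)\le e^{-C\log^2L}\quad\Longrightarrow\quad\nu_t(A)\le e^{-\log^2L}.$$

*(ii) For every measurable $\phi:\mathbb T\to[-1,1]$,*
$$\nu_t\left(\Big|\frac1{L^2}\sum_{x\in\omega}\phi(x/L)-\int_{\mathbb T}\phi\,\rho_t\Big|>\frac{C\log L}{L}\right)\le e^{-\log^2L}.$$

**Remark 1.2** (Rate). The number of disks is $N\asymp L^2$, and fluctuations of order $1/L$ are present at time zero. The rate in (ii) is therefore optimal up to the logarithm. Part (i) says more: it transfers every sufficiently likely property of the local Gibbs measure to the true law, including microscopic properties.

**Remark 1.3** (Other initial data). Suppose only that $\nu_0\le L^k\psi_{p_0}$. By linearity, the conclusions hold with $L^ke^{-\log^2L}$ on the right. This covers $\psi_{p_0}$ conditioned on any particle number of probability at least $L^{-k}$.

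**Remark 1.4** (Scope). The density threshold $R(p_*)$ is small, but it does not depend on $L$, $T$, $v$ or the profile. The limit is nonlinear, since $f^*(p)=\rho+\frac\pi2\rho^2+O(\rho^3)$. We do not treat high densities or dimensions $d\geq3$.

For gradient drifts, a condition on the initial profile suffices and the result is global in time.

**Corollary 1.5.** *Let $v=\nabla\Phi$, with $\Phi$ and $p_0$ smooth and $\max(p_0+\Phi)-\min\Phi\le p_*$. Let $\nu_0=\psi_{p_0}$. Then the conclusions of Theorem 1.1 hold for all $t\geq0$, with one constant $C$. For $t\geq C\log L$, one may replace $\rho_t$ in (ii) by $R(Z-\Phi)$, where the constant $Z$ is determined by the mass.*

### 1.2. Strategy

Hard cores present two difficulties. First, the force is a local time, so it is not controlled by an energy. Second, the disks obstruct each other. There are locally jammed configurations of arbitrarily small density [9], and a wall across the torus needs only $O(L)$ disks. Such a wall is invisible to entropy estimates with an error $o(L^2)$.

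We work with the backward equation. Given an event $A$, let $h_s=P_{t-s}1_A$. Then
$$\frac d{ds}\int h_s^2\,d\psi_{p_s}=2L^2\int|\nabla h_s|^2\,d\psi_{p_s}+\mathcal S(h_s^2)$$
for an explicit linear functional $\mathcal S$, the *source*. Since $0\le h_s\le1$, we may discard any set whose Gibbs measure is much smaller than $\int h_s^2\,d\psi_{p_s}$. If we lose only powers of $\log L$, we therefore meet only clusters of polylogarithmic size.

We estimate the source in three steps.

1. We remove the collision forces by moving each cluster rigidly. A birth and death dynamics then expresses $\mathcal S(g)$ through the increments $g(\omega+x)-g(\omega)$.
2. We replace these increments by others in which the added disk can escape to a percolating network of empty cells.
3. We transport the added disk along this network, one dyadic scale at a time. In two dimensions all scales contribute comparably, and the total loss is $\log^2L$.

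The second step is the main one. Simply emptying a cage of size $k$ can change the probability of a configuration by a factor exponential in $k$, which is too large. Instead we sweep a line across the cage, replacing its disks by a fresh sample in a way that preserves the Gibbs measure. The fresh sample contains only obstacles of size $\log k$, and these can be emptied. The resulting cost is $e^{C\log^2k}$.

### 1.3. Related work

The particle approximation in [4] requires very many neighbors per particle. For porous medium and height constrained equations, Kim and Park [10] recently obtained convergence whenever the number of neighbors diverges. McSwiggen and Serfaty [13] treat deterministic short range interactions in one dimension.

For Brownian particles with a bounded number of neighbors and a smooth potential, Varadhan [21] proved the hydrodynamic limit in one dimension. Buttà and Lebowitz [3] treated all dimensions away from phase transitions, and Uchiyama [20] proved a conditional result for more general potentials. For hard cores, the rigorous results known to us [7, 16] are one dimensional and use a change of variables to independent particles. Bruna and Chapman [1] derived the first nonlinear correction in dimensions two and three by formal asymptotics.

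Several of our tools come from earlier work.

- Comparison with a moving local Gibbs measure is Yau's method [22]. Weighted $L^2$ estimates for semigroups go back to Davies [5].
- Jara and Menezes [8] used multiscale flows to obtain a logarithmic entropy bound for exclusion processes in two dimensions. Our third step adapts their idea.
- The birth and death coupling and the associated covariance formula are standard [6, 18].
- Bounding the congestion of a sequence of allowed moves is a common technique for kinetically constrained models [12].

### 1.4. Organization of paper

Section 2 collects properties of local Gibbs measures, whose proofs are in the appendix. Section 3 removes the cages. Section 4 estimates the source, and Section 5 proves Theorem 1.1.

## 2. Preliminaries

### 2.1. Notation

In Sections 2–4 we fix $M\geq1$ and a profile $p\le p_*$ with $\|p\|_{C^2(\mathbb T)}\le M$. We set $z(x)=e^{p(x/L)}$ and $z_*=e^{p_*}$, and write $\mathbb P$ and $\mathbb E$ for probability and expectation under $\psi_p$. Constants $C,c>0$ may depend on $M$ but not on $L$, which is always large. We shall decrease $z_*$ finitely many times, independently of $M$. We identify a disk with its center.

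Divide $\mathbb T_L$ into square *cells* with side in $(1,2]$, so that the number of cells per side is a power of two. Each cell contains a bounded number of disks. Let $\Lambda_n(Q)$ be the square of $(2n+1)^2$ cells centered at the cell $Q$. For $r=1,2,4,\dots$, let $\mathcal B_r$ be the dyadic partition into *blocks* of $r\times r$ cells. For a union of cells $B$, we write $|B|$ for its number of cells and $X(B)=\sum_{Q\subset B}X_Q$.

The *vacant set* is $\mathcal V(\omega)=\{x:\operatorname{dist}(x,\omega)>1\}$. For $x\in\mathcal V(\omega)$, put $D_xg(\omega)=g(\omega+x)-g(\omega)$. A *kernel* is a function $K(x,\omega)$ that vanishes for $x\notin\mathcal V(\omega)$, and
$$\langle K,Dg\rangle=\mathbb E\int K(x,\omega)D_xg(\omega)\,dx .$$

The definition of $\psi_p$ gives the Georgii–Nguyen–Zessin identity
$$\mathbb E\sum_{x\in\omega}F(x,\omega-x)=\mathbb E\int_{\mathcal V(\omega)}F(x,\omega)z(x)\,dx.\tag{2.1}$$
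By iteration, the $k$-point correlation functions are at most $z_*^k$. Likewise, for $G\geq0$ and $\Delta\subset\mathbb T_L$,
$$\mathbb E\int_{Q\cap\mathcal V(\omega)}G(\omega+x)\,dx\le C\,\mathbb EG,\qquad \mathbb E\sum_{A\subset\omega\cap\Delta}G(\omega\setminus A)\le e^{z_*\operatorname{area}(\Delta)}\,\mathbb EG.\tag{2.2}$$
These facts also hold for the Gibbs measure of disks confined to a subset of $\mathbb T_L$.

### 2.2. Local Gibbs measures

**Lemma 2.1** (Equation of state). *The function $R$ is smooth on $(-\infty,p_*]$, with $R>0$ and $R'>0$. If $\|q\|_{C^1(\mathbb T)}\le C$ and $g=\sum_{x\in\omega}\phi(x)$ with $\phi$ bounded, then*
$$\mathbb Eg=\int_{\mathbb T_L}\phi(x)\,R(p(x/L))\,dx+O(\|\phi\|_1/L),$$
$$\operatorname{Cov}\Big(\sum_{x\in\omega}q(x/L),\,g\Big)=\int_{\mathbb T_L}\phi(x)\,\big(R'(p)q\big)(x/L)\,dx+O(\|\phi\|_1/L).$$

**Lemma 2.2** (Covariance formula). *There is a linear map $F\mapsto\mathcal KF$ from bounded functions to kernels such that $\operatorname{Cov}(F,g)=\langle\mathcal KF,Dg\rangle$ for all bounded $g$. If $\Delta$ is a union of cells, $F$ depends only on $\omega\cap\Delta$, and $n\geq2$, then the following hold.*

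*(i) We have $|\mathcal KF(x,\omega)|\le C\|F\|_\infty e^{-\operatorname{dist}(x,\Delta)}$ and*
$$\mathbb E\int_Q|\mathcal KF|\,dx\le C\big(\|F\|_\infty\,\mathbb E|F|\big)^{1/2}e^{-\operatorname{dist}(Q,\Delta)/2}.$$

*(ii) Deleting disks at distance at least $n$ from $\Delta\cup\{x\}$ changes $\mathcal KF(x,\omega)$ by at most $C|\Delta|e^{-n/2}\|F\|_\infty$.*

*(iii) Conditioning on the disks at distance at least $n$ from $\Delta$ changes the law of $\omega\cap\Delta$ by at most $C|\Delta|e^{-n/2}$ in total variation.*

### 2.3. Tame fields

Let $n_*$ be the power of two in $[\log^5L,\,2\log^5L)$. We write $\Gamma(n)$ for any bound of the form $Ce^{C\log^2n}$. Thus
$$\Gamma(n)e^{-cn}\le Ce^{-cn/2},\qquad\Gamma(n_*)=L^{o(1)}.$$
A field $F(x,\omega)$ has *range* $\ell$ if it depends only on $x$ and the disks within distance $\ell$ of $x$. Put $\|F\|=\sup_Q\mathbb E\int_Q|F|\,dx$. A family $(X_Q)$ is regarded as a field that is constant on cells.

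**Definition 2.3** (Tame). A field $F$ is *tame* if for each $n\geq1$ there is a field $F^{(n)}$ of range $Cn$ with
$$|F^{(n)}|\le\Gamma(n),\qquad\|F-F^{(n)}\|\le Ce^{-cn},\qquad F^{(n)}=F\ \text{ for }n\geq n_* .$$

Taking differences, we can write a tame field as a sum over powers of two,
$$F=\sum_{n\le n_*}F_n,\qquad F_n\text{ of range }Cn,\qquad|F_n|\le\Gamma(n),\qquad\|F_n\|\le Ce^{-cn}.\tag{2.3}$$
In particular, $\mathbb E\int_Q|F|^j\,dx\le C_j$ for every $j$.

**Lemma 2.4** (Concentration). *Let $1\le u\le4\log^3L$ and $B\in\mathcal B_r$.*

*(i) If $(X_Q)$ is tame and has mean zero, then $\mathbb EX(B)^4\le Cr^4$. If also $r\geq L^{1/3}$, then*
$$\mathbb P\Big(\sum_{B'\in\mathcal B_r}\frac{X(B')^2}{r^2}>C\Big(\frac{L^2}{r^2}+u\Big)\Big)\le Ce^{-u}.$$

*(ii) If $0\le X_Q\le\beta$, $\mathbb EX_Q\le C$, and $X$ has range $\ell\geq n_*$, then*
$$\mathbb P\big(X(B)>Cr^2+Cu\beta\ell^2\big)\le Ce^{-u}.$$

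## 3. Cages and Free Positions

### 3.1. The network of open cells

A cell $Q$ is *clear* if $\Lambda_1(Q)$ contains no disk. Clear cells lie in $\mathcal V(\omega)$. Paths and components of cells use adjacency across edges, whereas $*$-paths also allow adjacency at corners. These notions refer to the periodic lift to $\mathbb R^2$, and diameters are measured in cells, in the maximum norm.

A clear cell is *open* if its clear component has diameter at least $10n_*$. An *$n$-circuit around $Q$* is a simple closed path of clear cells in $\Lambda_{2n}(Q)\setminus\Lambda_n(Q)$ that surrounds $Q$. We use the standard planar duality between paths and $*$-paths [2].

**Lemma 3.1** (Peierls bounds). *For $n\le n_*$, each of the following events has probability at most $Ce^{-cn}$:*

*(i) $Q$ lies in a clear component of diameter at least $n$ that is not open;*

*(ii) there is no open $n$-circuit around $Q$.*

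*Proof.* Among any $k$ cells, at least $k/25$ have disjoint neighborhoods $\Lambda_1$. The probability that none of the $k$ cells is clear is thus at most $(36z_*)^{k/25}$. For small $z_*$, a self-avoiding $*$-path of $k$ cells that are not clear therefore starts at a given cell with probability at most $e^{-k}$.

In case (i), a closed $*$-path of this kind, of length at least $n$, surrounds $Q$. In case (ii), either such a $*$-path crosses the annulus, or (i) occurs for a cell of the annulus. Union bounds conclude the proof. ∎

The *anchor* $a(Q)$ is the first open cell among $Q$ and the $2n_*$ cells to its right, if there is one. A point $x\in Q$ is *free* for $\omega$ if $a(Q)$ exists and the horizontal segment from $x$ to $a(Q)$ lies in $\mathcal V(\omega)$.

Our goal is to replace a tame kernel by one supported on free points. We ignore the null sets on which two points have the same abscissa or a point lies on the boundary of a cell.

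### 3.2. Opening one cage

Fix a cell $Q$, an integer $1\le k\le n_*$, and a simple closed path of cells $\gamma\subset\Lambda_{2k}(Q)\setminus\Lambda_k(Q)$ surrounding $Q$. Let $U$ be the union of the cells inside $\gamma$ that do not touch $\gamma$, even at a corner. In this subsection configurations are subsets of $U$, and $\mathbb E_U$ denotes expectation under their Gibbs measure.

Let $\Pi$ be an independent Poisson process of intensity $z$ on $U$. To *sweep* a set $U'\subset U$, visit the points of $(\omega\cup\Pi)\cap U'$ from right to left. Delete each point of $\omega$, and insert each point of $\Pi$ that is vacant when visited. Let $\omega_0=\omega,\omega_1,\dots,\omega_s$ be the successive distinct configurations. Inserted disks are never deleted, so $s\le Ck^2$.

**Lemma 3.2** (Sweep). *For $G\geq0$, we have $\mathbb E_U\sum_{j=0}^sG(\omega_j)\le Ck^2\,\mathbb E_UG$.*

*Proof.* We may assume that $G$ is bounded. Cut $U'$ into thin vertical strips, and resample them from right to left, each from its conditional Gibbs law given the rest. This can be done as follows. Empty the strip and propose the vacant points of $\Pi$ in it. If two of these are incompatible, use an independent sample from the conditional law instead.

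Every state of this chain has the Gibbs law. Given the state $\eta$, the probability that resampling a strip $\Sigma$ changes it is at most $\#(\eta\cap\Sigma)+\int_\Sigma z$. For fixed $\eta$, the sum of these bounds over the strips is at most $Ck^2$. This proves the inequality for the successive distinct states of the chain.

If no strip contains two points of $\omega\cup\Pi$, those states are exactly $\omega_0,\dots,\omega_s$. The probability of this event tends to one as the strips become thin. ∎

**Lemma 3.3** (One cage). *Let $F$ be a bounded kernel supported on $x\in Q$. There is a kernel $F'$, supported on $x\in U$ and depending linearly on $F$, with the following properties.*

*(i) $\mathbb E_U\int F\,D_xg\,dx=\mathbb E_U\int F'D_xg\,dx$ for all bounded $g$.*

*(ii) $\|F'\|_\infty\le\Gamma(k)\|F\|_\infty$ and $\mathbb E_U\int|F'|\,dx\le\Gamma(k)\,\mathbb E_U\int|F|\,dx$.*

*(iii) If $F'(x,\omega)\ne0$, then a rightward segment in $\mathcal V(\omega)$ joins $x$ to a cell that is connected to $\gamma$ by clear cells on or inside $\gamma$. The segment has length at most $C\log(2k)$ and does not cross $\gamma$.*

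*Proof.* Call a cell $Q'$ *black* if $\Lambda_3(Q')$ contains $Q$ or a point of $\Pi$, and *white* otherwise. Call $\Pi$ *good* if no black $*$-path has diameter $m=\lceil C\log(2k)\rceil$ or more. By the argument of Lemma 3.1, $\Pi$ is good with probability at least $1/2$, provided $z_*$ is small and the constant in $m$ is large. We condition on this event.

*Step 1: sweeping.* Given $x\in Q\cap\mathcal V(\omega)$, sweep $U'=\{w\in U:|w-x|>1\}$. The point $x$ remains vacant, and
$$D_xg(\omega)=D_xg(\omega_s)+\sum_{j=1}^s\big[g(\omega_j)-g(\omega_{j-1})\big]-\sum_{j=1}^s\big[g(\omega_j+x)-g(\omega_{j-1}+x)\big].\tag{3.1}$$
Each term has the form $\pm D_{x'}g(\eta)$, where $x'\in U$ and
$$\text{every disk of $\eta$ to the right of $x'$ belongs to }\Pi\cup\{x\}.\tag{3.2}$$

*Step 2: emptying a small region.* Fix such a pair $(x',\eta)$. Index the cells by $\mathbb Z^2$, with $x'$ in cell $(0,0)$. Since $\Pi$ is good, duality provides three white paths, which we choose by a fixed rule:

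- a path $\alpha^+$ from column $2$ to the outside of $\Lambda_{2k}(Q)$ and past column $m+2$, within $[2,\infty)\times[1,m+1]$;
- a similar path $\alpha^-$ within $[2,\infty)\times[-m-1,-1]$;
- a vertical crossing $\alpha^0$ of $[2,m+2]\times[-m-1,m+1]$.

Their union $\alpha$ is connected. By (3.2), its cells are clear for $\eta+x'$. Hence each cell of $\alpha$ inside $\gamma$ is connected to $\gamma$ by clear cells on or inside $\gamma$.

Extend $\alpha^+$ and $\alpha^-$ horizontally from their first cells through columns $1$ and $0$. Let $Z$ be the closed union of the cells of $\gamma$, of $\alpha$ and of these extensions. Let $H$ be the closed half plane to the right of $x'$, and let $O$ be the component of $H\setminus Z$ containing $x'$. The paths enclose $O$, so it lies inside $\gamma$ and within $m+2$ cells of $x'$. By (3.2) and the definition of white, every disk of $\eta$ in $H$ is at distance greater than one from $Z$.

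List $\eta\cap O$ from right to left as $w_1,\dots,w_l$, and put $\eta_i=\eta\setminus\{w_1,\dots,w_i\}$. Then
$$D_{x'}g(\eta)=D_{x'}g(\eta_l)+\sum_{i=1}^lD_{w_i}g(\eta_i+x')-\sum_{i=1}^lD_{w_i}g(\eta_i).\tag{3.3}$$
We claim that each term $D_wg(\zeta)$ on the right satisfies the condition in (iii).

Follow the rightward ray from $w$ until it meets $Z$. It cannot first meet an extension, since the extensions begin to the left of $H$. It thus stops at a cell of $\gamma$, or at a cell of $\alpha$ inside $\gamma$.

Along this segment, the distance to every disk on the left of $w$ increases, so it remains greater than one. Suppose that a disk $w'\in\zeta$ on the right of $w$ is within distance one of a point $w''$ of the segment. Then $[w',w'']\subset H\setminus Z$, so $w'\in O$. But all such disks have already been deleted. This proves the claim.

*Step 3: counting.* Inserting (3.3) into (3.1) gives an identity
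$$D_xg(\omega)=\sum\pm D_wg(\zeta)\tag{3.4}$$
with at most $Ck^2m^2$ terms. In each term, $\zeta+w$ is obtained from some $\omega_j$ or $\omega_j+x$ by deleting disks in one of $Ck^2$ fixed squares of area $Cm^2$. Each choice of this configuration, of the deleted set and of $w$ occurs a bounded number of times.

Let $G(w,\zeta)\geq0$. We apply, in order, Lemma 3.2, the two bounds in (2.2), and (2.1). The conditioning on $\Pi$ costs at most a factor two. This gives
$$\mathbb E_U\int_{Q\cap\mathcal V(\omega)}\sum G(w,\zeta)\,dx\le Ck^4e^{Cm^2}\,\mathbb E_U\sum_{w\in\omega}G(w,\omega-w)\le\Gamma(k)\,\mathbb E_U\int_{U\cap\mathcal V(\omega)}G(w,\omega)\,dw,$$
where the first sum runs over the terms of (3.4). Consequently the signed measure
$$G\longmapsto\mathbb E_U\int_QF(x,\omega)\sum\pm G(w,\zeta)\,dx$$
has a density $F'$ bounded by $\Gamma(k)\|F\|_\infty$. Property (i) follows from (3.4), and (iii) follows from Step 2. The $L^1$ bound follows from the bound on the number of terms. ∎

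### 3.3. Opening all cages

**Proposition 3.4** (Reduction to free points). *For every tame kernel $K$ there is a tame kernel $K'$, supported on free points, such that for all bounded $g$,*
$$|\langle K-K',Dg\rangle|\le e^{-cn_*}\|Dg\|_\infty .$$

*Proof.* Decompose $K=\sum K_n$ into kernels as in (2.3). For powers of two $n\le k\le n_*$, let $E_{Q,n,k}$ be the event that $k$ is the smallest power of two, at least $n$, for which there is an open $k$-circuit around $Q$. Put
$$F_{Q,k}=1_Q(x)\sum_{n\le k}K_n1_{E_{Q,n,k}} .$$
If $n<k$, the event $E_{Q,n,k}$ excludes an open $k/2$-circuit. Lemma 3.1 and (2.3) therefore give
$$|F_{Q,k}|\le\Gamma(k),\qquad\|F_{Q,k}\|\le Ce^{-ck},\qquad\Big\|K-\sum_{Q,k}F_{Q,k}\Big\|\le Ce^{-cn_*}.$$

Let $\gamma(\omega)$ be the outermost $k$-circuit around $Q$. An open $k$-circuit exists exactly when $\gamma(\omega)$ exists and is open. In that case a circuit inside $\gamma(\omega)$ is open exactly when it is connected to $\gamma(\omega)$. Thus $F_{Q,k}$ is the indicator that $\gamma(\omega)$ is open, multiplied by a field of range $Ck$.

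Fix $\gamma$, with $U$ as in Section 3.2. The events $\{\gamma(\omega)=\gamma\}$ and $\{\gamma\text{ is open}\}$ depend only on $\omega\setminus U$. On the first event, the disks outside $U$ affect neither vacancy nor clearness on or inside $\gamma$. Given those disks, $\omega\cap U$ has the law used in Section 3.2.

We can therefore apply Lemma 3.3 conditionally on $\omega\setminus U$. This gives a kernel $F'_{Q,k}$, supported on free points of $\Lambda_{2k}(Q)$, with
$$\langle F'_{Q,k},Dg\rangle=\langle F_{Q,k},Dg\rangle,\qquad|F'_{Q,k}|\le\Gamma(k),\qquad\|F'_{Q,k}\|\le Ce^{-ck}.$$
It is again the indicator that $\gamma(\omega)$ is open, multiplied by a field of range $Ck$ bounded by $\Gamma(k)$.

Set $K'=\sum_{Q,k}F'_{Q,k}$. To define $K'^{(n)}$ for $n\le n_*$, keep only the terms with $k\le n$, and replace $n_*$ by $n$ in the definition of open. Lemma 3.1(i) and the bounds above give $\|K'-K'^{(n)}\|\le Ce^{-cn}$. Hence $K'$ is tame. ∎

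## 4. Properties of the Source

Fix a vector field $\xi$ with $\|\xi\|_{C^2(\mathbb T)}\le M$, and write $\xi_i=\xi(x_i/L)$. For bounded $g\in W^{1,1}(\Omega)$, define
$$\mathcal S(g)=L\,\mathbb E\sum_i\xi_i\cdot\nabla_ig+\operatorname{Cov}\Big(\sum_iq(x_i/L),\,g\Big),\qquad q=\frac{\nabla\cdot(R(p)\xi)}{R'(p)}.\tag{4.1}$$

### 4.1. Rigid motion of clusters

**Lemma 4.1** (Representation of the source). *There are a vector field $b=(b_i)$ on $\Omega$ and a tame kernel $K$, supported on free points, with the following properties.*

*(i) For bounded $g\in W^{1,1}(\Omega)$,*
$$\Big|\mathcal S(g)-L\,\mathbb E\sum_i(\xi_i-b_i)\cdot\nabla_ig-\langle K,Dg\rangle\Big|\le e^{-cn_*}\|Dg\|_\infty .$$

*(ii) The sum $\sum_i|\xi_i-b_i|^2$ is always at most $CL^2$. It is at most $C$ outside an event of probability $e^{-2\log^3L}$.*

*(iii) $\big|\mathbb E\int_BK\,dx\big|\le Cr$ for every $B\in\mathcal B_r$.*

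*Proof.* Let $\mathcal C_i^\tau$ be the component of $i$ in the graph that joins disks at distance less than $\tau$, and let $m_i=\#\mathcal C_i^4$. We count labeled spanning trees and use the bound on correlation functions. For $\phi\geq0$ and small $z_*$, this gives
$$\mathbb E\sum_i\phi(x_i)1_{\{m_i\geq n\}}\le z_*\|\phi\|_1\,\frac{n^{n-2}(16\pi z_*)^{n-1}}{(n-1)!}\le Ce^{-n}\|\phi\|_1.\tag{4.2}$$
Define
$$b_i=\int_2^3\frac1{\#\mathcal C_i^\tau}\sum_{j\in\mathcal C_i^\tau}\xi_j\;d\tau .$$
The integrand is within $Cm_i/L$ of $\xi_i$. Moving one disk a small distance $\varepsilon$ changes the graph only for a set of $\tau$ of measure $C\varepsilon$, because a disk has boundedly many neighbors. Hence $b$ is locally Lipschitz and
$$|b_i-\xi_i|+|\nabla_i b_i|\le Cm_i/L.\tag{4.3}$$
Property (ii) follows from (4.2), (4.3) and Lemma 2.4(ii), applied to $X_Q=\sum_{x_i\in Q}\min(m_i,n_*)^2$.

We have $b_i=b_j$ whenever $|x_i-x_j|<2$. Thus $b\cdot\nabla$ annihilates any cutoff $\prod_{i<j}\chi(|x_i-x_j|)$ in which $\chi$ vanishes near $1$ and equals one on $[3/2,\infty)$. Letting such cutoffs increase to one, we may integrate by parts with no boundary term:
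$$L\,\mathbb E\sum_ib_i\cdot\nabla_ig=-\mathbb E\Big[g\sum_i\big(L\nabla_i\cdot b_i+b_i\cdot(\nabla p)(x_i/L)\big)\Big].$$
Taking $g=1$ shows that the last sum has mean zero. Therefore
$$\mathcal S(g)-L\,\mathbb E\sum_i(\xi_i-b_i)\cdot\nabla_ig=\operatorname{Cov}(F,g)=\langle\mathcal KF,Dg\rangle,$$
where $F=\sum_i\big(q(x_i/L)-L\nabla_i\cdot b_i-b_i\cdot(\nabla p)(x_i/L)\big)$.

Let $F_{Q,j}$ be the part of this sum with $x_i\in Q$ and $m_i=j$. It depends only on the disks within distance $4j$ of $Q$, and it satisfies $|F_{Q,j}|\le Cj$ and $\mathbb E|F_{Q,j}|\le Ce^{-cj}$. Put
$$K^{(n)}(x,\omega)=\sum_{j\le n}\ \sum_{\operatorname{dist}(x,Q)\le10n}\mathcal KF_{Q,j}\big(x,\{w\in\omega:|w-x|\le30n\}\big).$$
By Lemma 2.2(i) and (ii), $|K^{(n)}|\le Cn^4$ and $\|\mathcal KF-K^{(n)}\|\le Ce^{-cn}$. So $K^{(n_*)}$ is tame. Applying Proposition 3.4 to it gives a kernel $K$ satisfying (i).

To prove (iii), take $g=\sum_i\phi(x_i)$ in (i), with $\phi$ smooth. Then $D_xg=\phi(x)$. Evaluate $\mathcal S(g)$ by Lemma 2.1. The two leading terms cancel after an integration by parts, by the choice of $q$. The term containing $\xi_i-b_i$ is $O(\|\nabla\phi\|_1)$ by (4.2) and (4.3). Hence
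$$\Big|\mathbb E\int\phi K\,dx\Big|\le C\|\nabla\phi\|_1+C\|\phi\|_1/L+e^{-cn_*}\|\phi\|_\infty .$$
Now let $\phi$ approximate $1_B$. ∎

### 4.2. Transport of the added disk

**Proposition 4.2** (Transport estimate). *Let $K$ be as in Lemma 4.1 and let $\log^2L\le y\le\log^3L$. If $h\in H^1(\Omega)$ and $0\le h\le1$, then*
$$|\langle K,D(h^2)\rangle|\le L^2\,\mathbb E|\nabla h|^2+Cy\,(\mathbb Eh^2+e^{-y}).$$

*Proof.* Write $g=h^2$ and $\kappa_Q=\int_QK\,dx$, and let $\bar\kappa$ be the average of $\kappa_Q$ over all cells. For a block $B\neq\mathbb T_L$, let $\hat B$ be its dyadic parent. Set
$$\sigma_r(Q)=\frac1r\sum_{B\in\mathcal B_r:\ Q\subset\hat B}|\kappa(B)|,\qquad\theta(x,\omega)=\sum_Q\frac{1_{a(Q)}(x)}{\operatorname{area}(Q)},$$
where cells without an anchor are omitted from the last sum.

Let $n_Q$ be the smallest power of two $n\le n_*$ for which there is an open $n$-circuit around $Q$. If there is none, put $n_Q=n_*$. By Lemma 3.1, $n_Q$ has exponential tails, and the event $\mathcal G$ that every cell has such a circuit satisfies $\mathbb P(\mathcal G^c)\le e^{-cn_*}$. Let
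$$I(x,\omega)=\{Q:x\in\Lambda_{2n_Q}(Q)\}.$$

*Step 1: an inequality on the vacant set.* Fix $\omega\in\mathcal G$ and a bounded $\phi\in W^{1,1}(\mathcal V(\omega))$. Let $u_Q$ be the mean of $\phi$ on $a(Q)$, and let $u_B$ be the mean of $u_Q$ over $Q\subset B$.

Let $Q'$ be adjacent to $Q$. Both anchors lie on or inside an open $n_Q$-circuit around $Q$. Being open, they are connected to this circuit. They are thus joined by a clear path in $\Lambda_{2n_Q}(Q)$, and
$$|u_Q-u_{Q'}|\le C\int_{\Lambda_{2n_Q}(Q)\cap\mathcal V(\omega)}|\nabla\phi|.\tag{4.4}$$

Telescoping over scales and using the discrete $\ell^1$ Poincaré inequality on each $\hat B$, we get
$$\Big|\sum_Q(\kappa_Q-\bar\kappa)u_Q\Big|=\Big|\sum_r\sum_{B\in\mathcal B_r}\kappa(B)(u_B-u_{\hat B})\Big|\le C\sum_{Q\sim Q'}|u_Q-u_{Q'}|\sum_r\sigma_r(Q).\tag{4.5}$$

For a free point $x\in Q$, compare $\phi(x)$ with the mean of $\phi$ on the horizontal chord of $a(Q)$ at the same height. Then compare this mean with $u_Q$. Multiplying by $|K|$ and integrating over $Q$ gives
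$$\int_Q|K|\,|\phi-u_Q|\le C\int_{\Lambda_{2n_Q}(Q)\cap\mathcal V(\omega)}|\nabla\phi|\,k_Q.\tag{4.6}$$
Here $k_Q(x,\omega)$ is $\int_Q|K|$ plus the integral of $|K|1_Q$ over the horizontal line through $x$.

Combining (4.4)–(4.6), we obtain
$$\Big|\int\phi\,(K-\bar\kappa\theta)\,dx\Big|\le\int_{\mathcal V(\omega)}|\nabla\phi|\,J\,dx,\qquad J(x,\omega)=C\sum_{Q\in I(x,\omega)}\Big(k_Q(x,\omega)+\sum_r\sigma_r(Q)\Big).$$
For almost every $\omega\in\mathcal G$ we may take $\phi(x)=D_xg(\omega)$. By (2.1) and Young's inequality,
$$|\langle K-\bar\kappa\theta,Dg\rangle|\le L^2\,\mathbb E|\nabla h|^2+C\,\mathbb E[g\,\Xi]+e^{-cn_*},\qquad\Xi=\frac1{L^2}\sum_{x\in\omega}J(x,\omega-x)^2.\tag{4.7}$$

*Step 2: the size of $\Xi$.* We show that $\Xi\le Cy$ outside an event of probability $e^{-2y}$.

The effect of one disk on $K$ is measured by
$$\delta(x,\omega)=\int|K(x',\omega+x)-K(x',\omega)|\,dx',\qquad x\in\mathcal V(\omega).$$
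The term $K_n$ in (2.3) contributes only for $|x'-x|\le Cn$. Its contribution is at most $\Gamma(n)$ and, by (2.2), has norm at most $Ce^{-cn}$. So $\delta$ has bounded moments of all orders on each cell.

Deleting a disk $x$ does not increase any $n_Q$, and it changes $\sum_r\sigma_r(Q)$ by at most $C\delta(x,\omega-x)$. By the Cauchy–Schwarz inequality,
$$L^2\,\Xi\le C\sum_{Q'}Y_{Q'}+C\sum_QW_Q\Big(\sum_r\sigma_r(Q)\Big)^2,\tag{4.8}$$
where
$$Y_{Q'}=\sum_{x\in\omega\cap Q'}\Big(\sum_{Q\in I(x,\omega)}(k_Q+\delta)(x,\omega-x)\Big)^2,\qquad W_Q=\sum_{x\in\omega:\ Q\in I(x,\omega)}\#I(x,\omega).$$
Both fields have range $Cn_*$ and are bounded by $L^{o(1)}$. They have bounded moments, by (2.1), Hölder's inequality and the exponential tails of $n_Q$.

We now apply Lemma 2.4 at most $CL^2$ times, always with $u=3y$. The exceptional events have total probability at most $e^{-2y}$. Part (ii) first gives
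$$Y(B)+W(B)\le C|B|\quad\text{for all }B\in\mathcal B_r\text{ with }r\geq L^{1/3}.\tag{4.9}$$
We claim that, for every $r$,
$$\frac1{L^2}\sum_QW_Q\sigma_r(Q)^2\le C\Big(1+\frac{yr^2}{L^2}\Big).\tag{4.10}$$

Suppose first that $r<L^{1/3}$. Lemmas 2.4(i) and 4.1(iii) give $\mathbb E\sigma_r(Q)^4\le C$, so $W_Q\sigma_r(Q)^2$ has bounded mean. This field is at most $r^2L^{o(1)}$ and has range $rL^{o(1)}$. Since $r^4L^{o(1)}\le L^2$, Lemma 2.4(ii) gives (4.10).

If $r\geq L^{1/3}$, then (4.9) bounds the left side of (4.10) by $CL^{-2}\sum_{B\in\mathcal B_r}\kappa(B)^2$. Lemmas 2.4(i) and 4.1(iii) then give (4.10).

Inserting these bounds into (4.8) and using Minkowski's inequality over the dyadic scales, we find
$$\Xi^{1/2}\le C\sum_r\big(1+\sqrt y\,r/L\big)\le C(\log L+\sqrt y)\le C\sqrt y .$$

*Step 3: the constant mode.* By (2.1),
$$|\langle\bar\kappa\theta,Dg\rangle|\le\mathbb E[g\,\Xi'],\qquad\Xi'=|\bar\kappa|\,|\Theta(\mathbb T_L)|+\frac C{L^2}\sum_{x\in\omega}(\delta\theta)(x,\omega-x),\tag{4.11}$$
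where
$$\Theta_Q=\sum_{x\in\omega\cap Q}\frac{\theta(x,\omega-x)}{z(x)}-\int_Q\theta(x,\omega)\,dx .$$
The kernel $\theta$ is tame: replace $n_*$ by $n$ in the definitions of open cells and anchors, and use Lemma 3.1. By (2.1), $\Theta$ is then tame and has mean zero.

Apply Lemma 2.4(i) to the single block $\mathbb T_L$, and use Lemma 4.1(iii) for the mean of $\kappa$. This gives $|\Theta(\mathbb T_L)|\le CL\sqrt y$ and $|\bar\kappa|\le C\sqrt y/L$. The last term of $\Xi'$ is at most $C$, as in (4.9). Thus $\Xi'\le Cy$ outside an event of probability $e^{-2y}$.

Finally, $\Xi+\Xi'\le L^C$ always, and $0\le g\le1$. Hence
$$\mathbb E[g(\Xi+\Xi')]\le Cy\,\mathbb Eg+2L^Ce^{-2y}.$$
Since $y\geq\log^2L$, the result follows from (4.7) and (4.11). ∎

## 5. Convergence Proof

### 5.1. The source is controlled by the dissipation

**Proposition 5.1.** *Let $\log^2L\le y\le\log^3L$. If $h\in H^1(\Omega)$ and $0\le h\le1$, then*
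$$|\mathcal S(h^2)|\le2L^2\,\mathbb E|\nabla h|^2+C\|\xi\|_{C^2}\,y\,(\mathbb Eh^2+e^{-y}).$$

*Proof.* Young's inequality and Lemma 4.1(ii) give
$$\Big|L\,\mathbb E\sum_i(\xi_i-b_i)\cdot\nabla_i(h^2)\Big|\le L^2\,\mathbb E|\nabla h|^2+C\,\mathbb Eh^2+e^{-y}.$$
Together with Lemma 4.1(i) and Proposition 4.2, this proves the claim when $\|\xi\|_{C^2}=M$. The case of smaller $\xi$ follows because $\mathcal S$ is linear in $\xi$. ∎

### 5.2. Identifying the limit

*Proof of Theorem 1.1.* Set $\xi_s=\nabla p_s+v$, and choose $M$ to bound $p_s$ and $\xi_s$ in $C^2$ for $s\in[0,T]$. Since $\nabla f^*(p)=R(p)\nabla p$, equation (PDE) reads
$$R'(p)\,\partial_sp=\nabla\cdot(R(p)\xi).$$
Thus $\partial_sp$ is the function $q$ in (4.1). Write $\mathbb E_s$ and $\mathcal S_s$ for the expectation and the source associated with $(p_s,\xi_s)$.

Let $y_1=C_1\log^2L$, with $C_1$ to be chosen, and suppose that $\psi_{p_t}(A)\le e^{-y_1}$. The function $h_s=P_{t-s}1_A$ takes values in $[0,1]$. It is continuous in $L^2$ on $[0,t]$. For $s<t$, it belongs to $H^1$ and is differentiable in $L^2$. Testing (1.1) with $h_s$ times the density of $\psi_{p_s}$ gives
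$$\frac d{ds}\mathbb E_sh_s^2=2L^2\,\mathbb E_s|\nabla h_s|^2+\mathcal S_s(h_s^2).\tag{5.1}$$

Define $y(s)$ by
$$e^{-y(s)}=\mathbb E_sh_s^2+e^{-y_1}.$$
Then $y(t)\geq y_1-\log2$, and $y(s)\le y_1\le\log^3L$ for large $L$. Whenever $y(s)\geq\log^2L$, we apply Proposition 5.1 with $y=y(s)$ to (5.1) and obtain
$$y'(s)\le C\|\xi_s\|_{C^2}\,y(s).$$
Integrating backward from $t$ gives
$$y(s)\geq(y_1-\log2)\exp\Big(-C\int_0^T\|\xi_\tau\|_{C^2}\,d\tau\Big),\tag{5.2}$$
as long as $y\geq\log^2L$ on $[s,t]$. Choose $C_1$ so that the right side of (5.2) is at least $2\log^2L$. By continuity, (5.2) then holds down to $s=0$. Therefore
$$\nu_t(A)=\mathbb E_0h_0\le(\mathbb E_0h_0^2)^{1/2}\le e^{-y(0)/2}\le e^{-\log^2L}.$$
This proves (i).

For (ii), the field $X_Q=\sum_{x\in\omega\cap Q}\phi(x/L)$ is tame. By Lemma 2.1,
$$\mathbb E_tX(\mathbb T_L)=L^2\int_{\mathbb T}\phi\rho_t+O(L).$$
Apply Lemma 2.4(i) to the centered field on the block $\mathbb T_L$, with $u=2y_1$. It shows that the event in (ii) has $\psi_{p_t}$-probability at most $e^{-y_1}$ once its constant $C$ is large. Part (i) completes the proof. ∎

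The constants depend on the solution only through $M$ and $\int_0^T\|\xi_s\|_{C^2}\,ds$.

## Appendix A

### A.1. Local Gibbs measures

*Proof of Lemma 2.1.* We use the Mayer expansion with the tree graph bound [15]. If $e\pi z_*<1$, the one point correlation function equals
$$z(x)\sum_{n\geq0}\frac1{n!}\int\varphi(x,x_1,\dots,x_n)\prod_{i=1}^nz(x_i)\,dx_i .$$
The Ursell function $\varphi$ depends only on the graph that joins points at distance at most one. It vanishes unless this graph is connected, and $\frac1{n!}\int|\varphi|\,dx_1\cdots dx_n\le(e\pi)^n$. The same series on $\mathbb R^2$, with constant $z=e^p$, equals $R(p)$. In particular, $R$ and $R'$ are both $e^p(1+O(e^p))$.

In the $n$th term, all points are within distance $n$ of $x$. Replacing each $z(x_i)$ by $z(x)$ therefore costs at most $Cn^2(e\pi z_*)^n/L$. The terms with $n<L/4$ then agree with those on $\mathbb R^2$, and the remaining terms are exponentially small. This proves the first formula.

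The covariance is the derivative of $\mathbb Eg$ under the perturbation $p\mapsto p+\tau q$. Differentiating the series and making the same replacement proves the second formula. ∎

*Proof of Lemma 2.2.* Let $T_\tau$ be the semigroup in which disks die at rate one and are born at rate $z(x)\,dx$ on the vacant set. By (2.1), it is reversible, with Dirichlet form $\mathbb E\int_{\mathcal V(\omega)}D_xF\,D_xg\,z\,dx$. It is ergodic, since it reaches the empty configuration. The covariance formula therefore holds with
$$\mathcal KF(x,\omega)=z(x)1_{\mathcal V(\omega)}(x)\int_0^\infty D_xT_\tau F(\omega)\,d\tau .$$

Couple the processes started from $\omega$ and $\omega+x$, using the same proposed births and the same deaths for common disks. Each discrepancy disappears at rate one. It creates new discrepancies, within distance one, at rate at most $\pi z_*$. The expected sum of $e^{-\operatorname{dist}(w,\Delta)}$ over the discrepancies $w$ thus decays at rate at least $1-e\pi z_*\geq1/2$. Hence
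$$|D_xT_\tau F|\le2\|F\|_\infty\,e^{-\tau/2-\operatorname{dist}(x,\Delta)}.\tag{A.1}$$

This gives the first bound in (i). By (2.2) and invariance, we also have $\mathbb E\int_{Q\cap\mathcal V(\omega)}|D_xT_\tau F|\,dx\le C\,\mathbb E|F|$. The geometric mean of this bound and (A.1) gives the second bound in (i). For (ii), delete the disks one at a time and sum (A.1).

For (iii), let $g$ depend only on the disks at distance at least $n$ from $\Delta$. Then $D_xg=0$ at smaller distances. By (i) and (2.2),
$$|\operatorname{Cov}(F,g)|\le C|\Delta|e^{-n/2}\|F\|_\infty\,\mathbb E|g|,$$
which is the dual form of (iii). ∎

### A.2. Concentration

*Proof of Lemma 2.4.* By Lemma 2.2(iii), the restrictions of $\omega$ to unions of cells at mutual distances at least $n_*$ can be coupled with independent copies, with failure probability $e^{-cn_*}$. We use this coupling throughout.

Suppose that $X$ has range $\ell\geq n_*$ and $|X_Q|\le\beta$. Split $B$ into blocks $B'$ whose side is a sufficiently large multiple of $\ell$, leaving $B$ whole if it is smaller. Divide these blocks into four classes by the parity of their coordinates. Bernstein's inequality in each class shows that, for $u\le\log^4L$ and outside an event of probability $Ce^{-u}$,
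$$|X(B)-\mathbb EX(B)|\le C\Big(u\sum_{B'}\operatorname{Var}X(B')\Big)^{1/2}+Cu\beta\ell^2.\tag{A.2}$$
In case (ii) we have $\operatorname{Var}X(B')\le C\beta\ell^2|B'|$, and the claim follows.

In case (i), consider a product of at most four variables $X_Q$, split into two groups at distance $n$. Replace each variable by its approximation of range $n/4$. Hölder's inequality, (2.3) and Lemma 2.2(iii) show that the two groups have covariance at most $Ce^{-cn}$. The second and fourth cumulants are therefore summable. This gives $\operatorname{Var}X(B')\le C|B'|$ and $\mathbb EX(B)^4\le Cr^4$.

If $r\geq L^{1/3}$, then $\beta\ell^2=L^{o(1)}$, and (A.2) yields
$$\mathbb P\big(X(B)^2/r^2>Cu\big)\le Ce^{-u}\qquad\text{for }1\le u\le\log^4L.$$
Truncate the variables $X(B)^2/r^2$, for $B\in\mathcal B_r$, at $C\log^4L$. This changes none of them outside an event of probability $CL^2e^{-\log^4L}$. The truncated variables have a uniformly bounded exponential moment. Divide $\mathcal B_r$ into four parity classes, couple with independent copies, and apply the exponential Chebyshev inequality. ∎

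### A.3. Long times

*Proof of Corollary 1.5.* The function $w=p+\Phi$ solves
$$R'(w-\Phi)\,\partial_tw=\nabla\cdot\big(R(w-\Phi)\nabla w\big).$$
The maximum principle keeps $w$ between its initial extrema. Hence $p\le p_*$ and the equation is uniformly parabolic. Classical parabolic theory [11] gives a global smooth solution, with all derivatives bounded uniformly in time.

Choose $Z$ so that $R(Z-\Phi)$ has the same mass as $\rho$. Then $w-Z$ has mean zero with respect to a weight bounded above and below, so $\|w-Z\|_2\le C\|\nabla w\|_2$. The excess of $\int(f(\rho)+\Phi\rho)$ over its value at $R(Z-\Phi)$ is comparable to $\|w-Z\|_2^2$, and its time derivative is $-\int\rho|\nabla w|^2$. Thus $w-Z$ decays exponentially in $L^2$, and by interpolation in $C^3$.

Since $\xi=\nabla w$, we have $\int_0^\infty\|\xi_s\|_{C^2}\,ds<\infty$. The constants in the proof of Theorem 1.1 are therefore independent of $T$. Finally, $\|\rho_t-R(Z-\Phi)\|_\infty\le1/L$ for $t\geq C\log L$. ∎
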